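\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Collision of Smooth g-SQG Patches]{Finite Time Singularity for Smooth Separated g-SQG Patches on the Plane for all $\alpha\in(0,\frac12)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

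\begin{abstract}
For every $\alpha\in(0,\frac12)$ we construct two bounded g-SQG patches on the plane, with $C^\infty$ boundaries and disjoint closures, that become singular in finite time. They collide at a single point, where each develops a corner with an explicit angle. Near that point the solution converges, after rescaling, to a smooth stationary patch whose scale tends to zero faster than any power of the remaining time. The construction uses no domain boundary, initial contact, forcing, or smallness of $\alpha$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\textbf{Background and motivation.}
The generalized surface quasi-geostrophic (g-SQG) equation is
\begin{equation}\label{gsqg}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=-\nabla^\perp(-\Delta)^{-1+\alpha}\theta ,
\end{equation}
with $\alpha\in(0,\frac12)$ and $(x_1,x_2)^\perp=(-x_2,x_1)$. The endpoints $\alpha=0$ and $\alpha=\frac12$ are the 2D Euler and SQG equations. In the patch problem, $\theta$ is a linear combination of characteristic functions of bounded domains that move with the flow. Smooth Euler patches stay smooth \cite{Che,BC}. For $\alpha>0$, smooth patches with disjoint boundaries are known to be locally well-posed \cite{Rod,Gan,KYZ,GP}, and the simulations in \cite{CFMR,SD} suggest that they can become singular. Proving this has been a central open problem for the model.

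The existing proofs of singularity formation for bounded patches all start from a contact. Kiselev, Ryzhik, Yao, and Zlato\v s \cite{KRYZ} treated patches that touch the boundary of a half-plane, for $\alpha<\frac1{24}$. Gancedo and Patel \cite{GP} reached $\alpha<\frac16$; see \cite{Zla,MTXX} for further half-plane results. Jeon and Zlato\v s \cite{JZ} transferred this scenario to $\R^2$ for $\alpha\le\frac16$ by proving well-posedness for $H^2$ patches that touch each other. They also explain why $\frac16$ is the limit of that theory. Without an initial contact, G\'omez-Serrano and Pasquariello \cite{GSP} recently found self-similar corner formation for an unbounded front with $\alpha\in(\frac78,1)$ in our normalization, and \cite{CDLM} gives blow-up for a forced equation with $\alpha\in(\frac12,1)$. Restrictions on how patches can collide were proved in \cite{GS,KL,JZ0}.

Here we settle the problem for bounded, smooth, initially separated patches, in the whole g-SQG range.

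\medskip
\textbf{The main results.}
A \emph{smooth patch solution} is a family of bounded domains with disjoint closures, whose boundaries are embedded curves that are $C^\infty$ in space and time and have normal velocity $u\cdot n$. Let $\HH=\R\times(0,\infty)$, let $R$ be the reflection across $\partial\HH$, and put
\[
I(\gamma)=\int_0^\infty\left(|e^{i\gamma}-\tau|^{-2\alpha}-\tau^{-2\alpha}\right)d\tau .
\]

\begin{theorem}\label{main}
Let $\alpha\in(0,\frac12)$. There are $T\in(0,\infty)$ and a smooth patch solution $\theta=\mathbf 1_{\Omega^t}-\mathbf 1_{R\Omega^t}$ to \eqref{gsqg} on $\R^2\times[0,T)$, with $\Omega^t$ simply connected and $\overline{\Omega^t}\subset\HH$, such that the following hold as $t\to T$.
\begin{enumerate}
\item For every $m>0$,
\[
(T-t)^{-m}\dist(\Omega^t,R\Omega^t)\to0\qquad\text{and}\qquad (T-t)^m\int_{\partial\Omega^t}(\mathrm{curvature})^2\to\infty .
\]
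\item $\partial\Omega^t$ converges, smoothly away from the origin, to a Jordan curve that meets $\partial\HH$ only at the origin. It has a corner there, whose angle $\gamma\in(0,\frac\pi2)$ solves
\begin{equation}\label{angle}
I(\gamma)=\cos\gamma\;I(2\gamma).
\end{equation}
\item Suitable translates and dilates of $\partial\Omega^t$ converge locally smoothly to the boundary of the stationary patch from Proposition \ref{profile}.
\end{enumerate}
\end{theorem}

Odd solutions on $\R^2$ are the same as solutions on the half-plane, so we also obtain the following.

\begin{corollary}
For every $\alpha\in(0,\frac12)$, a single smooth g-SQG patch on the half-plane that starts at a positive distance from the boundary can reach the boundary in finite time.
\end{corollary}

\emph{Remarks.} 1. By (1), the solution leaves the class of $H^2$ patches at time $T$. It is the unique solution with its initial data in the well-posedness class of \cite{KYZ}.

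2. The initial data are carefully prepared, and we do not claim that the singularity is stable. The theorem does not cover $\alpha=\frac12$ or a single patch on $\R^2$.

\medskip
\textbf{Overview of the proof of Theorem \ref{main}.}
We reverse time and construct a patch that touches $\partial\HH$ at a corner when $t=0$, and is smooth and detached for $t>0$. One side of the corner, the \emph{arm}, is transversal to $\partial\HH$. The other is tangent to $\partial\HH$ to infinite order, and we call it the \emph{film}. The thin layer of fluid under the film flows into the corner with a flux $\Phi(t)$ and lifts it off.

In Section \ref{S3} we show that a sector with angle \eqref{angle} is stationary. We then find smooth stationary patches inside it, one for each value of the flux. They are dilates of each other and are nested, much like the Hardt--Simon foliation near a minimizing cone \cite{HS}. Nestedness makes the second variation $\cA$ of the energy definite, and this is what replaces smallness of $\alpha$.

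In Section \ref{S4} we insert the stationary patch with flux $\Phi(t)$ into a formal power series solution with a corner. That series is built in Appendix \ref{SA}. Since $\Phi$ vanishes to infinite order at $t=0$, the waves emitted by the corner are $C^\infty$.

In Section \ref{S5} we correct the approximation. Its error is of size about $\Phi$, so we can afford almost no growth in the energy estimates. We use the flux as the unknown and commute the equation with a vector field that acts near the corner as a dilation. The leading commutator is then a negative multiple of $\cA$, which has a favorable sign at every order.

Solving away from the singular time and concluding by compactness goes back to Merle \cite{Mer}. Concentration of a stationary state at a prescribed rate is known from Krieger, Schlag, and Tataru \cite{KST}, and our commutator is analogous to the red-shift vector field of Dafermos and Rodnianski \cite{DR}. For Euler patches in an external strain, corner formation in infinite time was obtained by Denisov \cite{Den}.

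\section{Estimates on g-SQG velocity fields}\label{S2}

We write $\beta=2\alpha$, $s=1-\beta$, $p=2-\beta$, and $v\wedge w=v_1w_2-v_2w_1$. We fix a smooth non-increasing function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $k(x)=|x|^{-\beta}$ and
\[
G(x,y)=k(x-y)-k(x-Ry),\qquad G^+(x,y)=k(x-y)+k(x-Ry).
\]
For $x,y\in\HH$ we have
\begin{equation}\label{Gsize}
G(x,y)\approx|x-y|^{-\beta}\min\Big\{1,\frac{x_2y_2}{|x-y|^2}\Big\},\qquad \sup_x\int_{\{0<y_2<d\}}G(x,y)\,dy\lesssim d^{\,p}.
\end{equation}
For bounded $D\subset\HH$ put $\psi_D=\int_DG(\cdot,y)\,dy\in C^{1,s}$. The velocity generated by $\mathbf 1_D-\mathbf 1_{RD}$ is a negative multiple of $\nabla^\perp\psi_D$. Until the end of Section \ref{S6} we reverse and rescale time, so that the velocity is $\nabla^\perp\psi_D$.

Let $X(\sigma,t)$ parametrize $\partial D$ clockwise. We write $\partial=\partial_\sigma$, and a prime on a quantity defined on the curve means evaluation at $\sigma'$. In a frame moving with velocity $(-U(t),0)$, the patch equation is
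\begin{equation}\label{eq}
\Res(X):=X_t\wedge\partial X+\partial(\Psi\circ X)=0,\qquad \Psi:=\psi_D-U(t)x_2 .
\end{equation}
Green's theorem gives
\begin{equation}\label{grad}
\nabla\psi_D(x)-\nabla\psi_D(0)=\oint\Big(G(x,X')\,\partial X_2',\ \big[2k(X')-G^+(x,X')\big]\partial X_1'\Big)d\sigma'.
\end{equation}

Our parameter $\sigma$ will behave like the logarithm of the distance to the corner. Put $r=|X|$ and $\vt=X_2/r$. We call a curve \emph{admissible} if
\[
|\partial X|\approx r,\qquad|\partial^2X|\lesssim r,\qquad |X-X'|\gtrsim\min\{1,|\sigma-\sigma'|\}\max\{r,r'\},
\]
and the sets $\{\sigma:d\le r\le 2d\}$ have uniformly bounded measure. No lower bound on $\vt$ is assumed. Let
\[
\Gamma(\sigma,\sigma')=\begin{cases}r^{-\beta}|\sigma-\sigma'|^{-(1+\beta)/2}&|\sigma-\sigma'|\le1,\\ rr'\max\{r,r'\}^{-2-\beta}&|\sigma-\sigma'|>1.\end{cases}
\]

\begin{lemma}\label{kernel}
Let $X$ be admissible.

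(a) We have $G(X,X')\lesssim(\vt\vt')^{s/4}\Gamma$. The integrand in \eqref{grad} at $x=X$ is $O(r^s|\sigma-\sigma'|^{-\beta})$ for $|\sigma-\sigma'|\le1$, and is $O(r^s\min\{(r/r')^\beta,(r'/r)^s\})$ otherwise. With respect to the measure $r^\beta d\sigma$, the kernel $(r/r'+r'/r)^{1/2}\Gamma$ defines a bounded operator on $L^2$ and on $L^\infty$.

(b) Let $X$ depend on parameters. Let $Z^I$ be a product of derivatives in these and in $\sigma$, the latter acting on kernels as $\partial_\sigma+\partial_{\sigma'}$. Applying $Z^I$ to $G(X,X')$ or to the integrand gives a sum of terms that obey the bounds in (a), times products of the quantities
\begin{equation}\label{rel}
\frac{|Z^JX|+|\partial Z^JX|}r\quad\text{(within distance $1$ of $\sigma$ or $\sigma'$)},\qquad \frac{|Z^JX_2|}{X_2}\quad\text{(at $\sigma$ or $\sigma'$)}.
\end{equation}
In each product the indices $J$ add up to $I$. For terms containing the second quantity, the bound on the integrand can be replaced by $r'G(X,X')$.
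\end{lemma}

\begin{proof}
Part (a) follows from \eqref{Gsize}, the mean value theorem, and Schur's test. For (b), write $G$ and $G^+$ as $A^{-\beta/2}\mp(A+B)^{-\beta/2}$, where $A=|X-X'|^2$ and $B=4X_2X_2'$. Applying $(A\partial_A)^i(B\partial_B)^j$ to either kernel gives a function bounded by a multiple of that kernel, and by a multiple of $G$ if $j\ge1$. Derivatives of $\log B$ are controlled by the second quantity in \eqref{rel}. Derivatives of $\log A$ are controlled by the first, by admissibility. When $r\ll r'$ the integrand is a smooth homogeneous function that vanishes at $X=0$, so its derivatives retain the factor $r/r'$.
\end{proof}

We next compute the equation for normal perturbations of a moving curve $X$. Let $\cS=\partial_t+B(\sigma,t)\partial$ be any vector field, and let $L=\cS+(\partial B)$ be its action on densities, so that $L\partial=\partial\cS$. With the inward normal $\nu=-(\partial X)^\perp$, set $Y(\sigma,t,\eta)=X+\lambda\nu$, where $\lambda$ is the small solution of
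\[
\eta=\lambda|\partial X|^2+\tfrac12\lambda^2\,\nu\wedge\partial\nu .
\]
Then $Y_\eta\wedge Y_\sigma=1$. For a small function $\eta(\sigma,t)$, let $X^\eta=Y(\sigma,t,\eta(\sigma,t))$. Let $\Psi^\eta$ be its stream function, with the same $U$, and define
\[
\cN(\eta)=\Psi^\eta\circ X^\eta-\Psi\circ X+\int_0^\eta\cS Y\wedge Y_\eta\,d\tilde\eta .
\]
Here $\cS Y$ is taken at a fixed value of the third variable.

\begin{lemma}\label{normal}
We have $\Res(X^\eta)=\Res(X)+L\eta+\partial\cN(\eta)$. The derivative of $\cN$ at $\eta$ is the symmetric operator $\cA[\eta]=a-K$, where
\begin{equation}\label{A}
a=\nabla\Psi^\eta(X^\eta)\cdot Y_\eta+\cS Y\wedge Y_\eta,\qquad K\xi=\oint G\big(X^\eta(\sigma),X^\eta(\sigma')\big)\xi(\sigma')\,d\sigma' .
\end{equation}
\end{lemma}

\begin{proof}
We may replace $X_t$ by $\cS X$ in \eqref{eq}. For $V=X^{\tau\eta}$,
\[
\partial_\tau(\cS V\wedge\partial V)=L(V_\tau\wedge\partial V)+\partial(\cS V\wedge V_\tau)=L\eta+\partial(\eta\,\cS Y\wedge Y_\eta).
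\]
Integrating over $\tau\in[0,1]$ gives the first claim. The second holds because increasing $\eta$ by $\xi$ removes the area $\xi\,d\sigma$ from the patch.
\end{proof}

\section{A stationary corner and its desingularization}\label{S3}

For $\gamma\in(0,\frac\pi2]$ let $S=\{0<\arg x<\gamma\}$ and $\mathbf e=(\cot\gamma,1)$. Define
\[
\psi_0(x)=\int_S\big[G(x,y)-x_2\,\partial_{x_2}G(0,y)\big]dy .
\]
The integral converges because $\partial_{x_2}G(0,y)=2\beta y_2|y|^{-2-\beta}$, and $\psi_0$ is homogeneous of degree $p$. Formula \eqref{grad} holds for it, as one sees by truncating $S$. For functions on $(0,\infty)$ put
\[
\cA_0\xi(y)=\int_0^\infty G(y\mathbf e,y'\mathbf e)\big(\xi(y)-\xi(y')\big)dy',\qquad a_0=\int_0^\infty G(\mathbf e,y'\mathbf e)\,dy' .
\]

\begin{lemma}\label{corner}
Equation \eqref{angle} has a solution $\gamma\in(0,\frac\pi2)$. For this angle, $\psi_0\le0$ on $\HH\setminus S$ and $\psi_0\approx|x|^s\dist(x,\partial S)$ on $S$. We have $\partial_2\psi_0(x_1,0)=c_0x_1^s$ for $x_1>0$, with $c_0>0$. Moreover, $\cA_0y^{-s}$ is a positive constant.
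\end{lemma}

\begin{proof}
By \eqref{grad}, the radial derivative of $\psi_0$ at $e^{i\gamma}$ is $2\sin\gamma\,[I(\gamma)-\cos\gamma\,I(2\gamma)]$. The bracket is negative at $\gamma=\frac\pi2$. For small $\gamma$,
\[
I(\gamma)=\frac{\cos^s\gamma}s+\int_{-\cos\gamma}^\infty\big[(\tau^2+\sin^2\gamma)^{-\beta/2}-|\tau|^{-\beta}\big]d\tau=\frac1s-c\gamma^s+O(\gamma^2)
\]
with $c>0$. The bracket is then $c(2^s-1)\gamma^s+O(\gamma^2)>0$. So it has a zero, and for that angle $\psi_0=0$ on $\partial S$.

Next, \eqref{grad} gives $\partial_1\psi_0>0$ in $\HH$ and $c_0=2[I(0)-\cos\gamma\,I(\gamma)]$. This is positive because $I(\gamma)<I(0)=\frac1s$. The claims about $\psi_0$ follow by homogeneity.

Finally, $g(\tau)=G(\mathbf e,\tau\mathbf e)$ satisfies $g(1/\tau)=\tau^\beta g(\tau)$. Therefore
\[
\cA_0y^{-s}=\int_0^\infty g(\tau)(1-\tau^{-s})\,d\tau=\int_0^1g(\tau)(1-\tau^{-s})(1-\tau^{-1})\,d\tau>0.\qedhere
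\]
\end{proof}

Fix this $\gamma$. We denote by $N$ any set of the form $\{x\in S:\psi_0(x)\le C\}$. It consists of two layers of width $O((1+|x|)^{-s})$ along $\partial S$, so \eqref{Gsize} gives
\begin{equation}\label{Ntail}
\int_{N\cap\{|y|>d\}}G(x,y)\,dy\lesssim\min\Big\{1,\ \frac{x_2}d+d^{-sp}\Big\}\qquad(x\in\HH,\ d>0).
\end{equation}
If $D\subset S$ and $S\setminus D\subset N$, we define $\psi[D]=\psi_0-\int_{S\setminus D}G(\cdot,y)\,dy$. This function is increasing in $D$ and satisfies $\psi[\lambda D](\lambda x)=\lambda^p\psi[D](x)$. If $D=\{x_1\ge g(x_2)\}$, then
\begin{equation}\label{mono}
\partial_1\psi[D](x)=\int_0^\infty G\big(x,(g(y),y)\big)dy>0 .
\end{equation}

\begin{proposition}\label{profile}
There is $D_*\subset S$ with $S\setminus D_*\subset N$, bounded by a smooth admissible curve $X_*:\R\to\HH$ with $r\approx e^{|\sigma|}$, such that the following hold for $\psi_*=\psi[D_*]$.

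(a) $\psi_*=1$ and $|\nabla\psi_*|\approx r^s$ on the curve.

(b) For large $\sigma$ we have $X_*=y\mathbf e+(\xi_*(y),0)$ with $y=e^\sigma$, and $\partial^j\xi_*=O(1)$. For large $-\sigma$ we have $X_*=(x,h_*(x))$ with $x=e^{-\sigma}$, $h_*\approx x^{-s}$, and $\partial^jh_*=O(h_*)$.

(c) Let $a_*=|\nabla\psi_*|/|\partial X_*|$ and $T_*\varphi=\int G(X_*,X_*')\,\varphi'/a_*'\,d\sigma'$. There are $c>0$ and a continuous function $w_*\ge1$, equal to $1$ outside a compact set, such that $T_*w_*\le w_*-c$.
\end{proposition}

\begin{proof}
\textbf{A subsolution.} Let $\xi=\min\{1,y^{-s}\}$. For $y\ge1$ we have $\cA_0\xi\ge\cA_0y^{-s}$, and for $y\le1$ we have $\cA_0\xi=\int G\,(1-\xi)\gtrsim y$. Also $\int G\,|\xi(y)-\xi(y')|\,dy'\lesssim\min\{1,y\}$.

The shear $P_\tau(x)=(x_1+\tau\xi(x_2),x_2)$ satisfies $G(P_\tau x,P_\tau y)=(1+O(\tau))G(x,y)$. By \eqref{mono}, for small $\tau$,
\[
\frac d{d\tau}\psi[P_\tau S]\big(P_\tau(y\mathbf e)\big)=\int_0^\infty G\big(P_\tau(y\mathbf e),P_\tau(y'\mathbf e)\big)\big(\xi(y)-\xi(y')\big)dy'\gtrsim\min\{1,y\}.
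\]
Also $\partial_1\psi[P_\tau S]\circ P_\tau\approx\partial_1\psi_0$. Fix a small $\tau>0$. It follows that $\psi[P_\tau S]\circ P_\tau\gtrsim\min\{1,x_2\}+\psi_0$ on $S$, and hence
\[
\psi[P_\tau S]\gtrsim\min\{1,x_2(1+x_1)^s\}\qquad\text{on }P_\tau S .
\]
Remove from $P_\tau S$ the layer $\{x_2<d(1+x_1)^{-s}\}$. On the remaining set the above lower bound is at least $cd$, while the removal lowers $\psi$ by $O(d^{\,p})$. As $p>1$, taking $d$ small and dilating gives a set $\underline D$ with $S\setminus\underline D\subset N$ and $\psi[\underline D]\ge1$ on $\underline D$.

\smallskip
\textbf{Existence.} Let $D_0=S$ and $D_{n+1}=\{\psi[D_n]\ge1\}$. By induction and \eqref{mono}, these sets decrease, contain $\underline D$, and have the form $\{x_1\ge g_n(x_2)\}$. Their intersection $D_*$ satisfies $D_*=\{\psi_*\ge1\}$. It contains every $D$ on which $\psi[D]\ge1$, so
\begin{equation}\label{star}
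\lambda D_*\subset D_*\qquad(\lambda\ge1).
\end{equation}
By \eqref{mono}, $\partial D_*$ is a $C^1$ graph. Since $S\setminus D_*\subset N$, we have $d^{-p}\psi_*(d\,\cdot)\to\psi_0$ in $C^1_{\rm loc}(\overline\HH)$ as $d\to\infty$. Together with $D_*\subset\{\psi_0\ge1\}$, this gives (a) and the form of the two ends, with $\xi_*=O(y^{-s})$, $h_*\approx x^{-s}$, and bounded slopes.

\smallskip
\textbf{Regularity.} Along the lower end, \eqref{mono} gives
\[
\partial_1\psi_*\lesssim h_*x^{-\beta}+h_*^s\sup_{[x/2,2x]}|\partial_xh_*| .
\]
So $Q=x|\partial_xh_*|/h_*$ satisfies $Q(x)\lesssim1+x^{-sp}\sup_{[x/2,2x]}Q$. Starting from $Q\lesssim x^p$, finitely many iterations give $Q\lesssim1$.

Now dilate a neighborhood of any boundary point to unit size. The boundary is a graph whose slope is a quotient of the components of $\nabla\psi_*$, with the denominator bounded below. Suppose the graph function is bounded in $C^m$ for some real $m\ge1$. Split the part of \eqref{grad} near the diagonal into pieces on which the two graph variables differ by about $2^{-j}$.

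Differentiating with this difference fixed shows that the $j$th piece has $C^{m-1}$ norm $O(2^{-js})$. If we first differentiate once with the integration variable fixed, we see that it has $C^m$ norm $O(2^{j\beta})$. By interpolation, the sum is bounded in $C^{m-1+s/2}$. The rest of \eqref{grad} is smooth. Thus the graph is bounded in $C^{m+s/2}$, and by iteration in every $C^m$.

On the lower end we apply the same argument to $h_*/d$ and $\partial_1\psi_*/d$, where $d$ is the local size of the dilated $h_*$. The bounds are uniform in $d$. Indeed, the kernels depend on $\log h_*$ as in Lemma \ref{kernel}, the local part of $\partial_1\psi_*$ contains the factor $\partial_xh_*$, and its smooth part is odd in $x_2$. On the upper end we interpolate with $\xi_*=O(y^{-s})$. This proves (b) and admissibility.

\smallskip
\textbf{Positivity.} By \eqref{star} and scaling,
\[
\int_{D_*\setminus\lambda D_*}G(\lambda X_*,y)\,dy=\psi_*(\lambda X_*)-\lambda^p .
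\]
Let $w=X_*\cdot\nabla\psi_*=a_*\,X_*\wedge\partial X_*$. Dividing by $\lambda-1$ and letting $\lambda\downarrow1$ gives first $w\ge p$, and then $T_*w\le w-p$ by Fatou's lemma.

By Lemma \ref{kernel}(a), $T_*1\to0$ on the lower end. On the upper end,
\begin{equation}\label{conegap}
T_*1\to1-a_0^{-1}\cA_0y^{-s}<1 .
\end{equation}
Hence $\tilde w=\min\{w,C\}$ satisfies $T_*\tilde w\le\tilde w-c$ for large $C$. So $\sum T_*^n$ converges on $L^\infty$. Since $T_*$ preserves continuous functions that vanish at infinity, so does $(1-T_*)^{-1}$.

Choose $z\ge0$ in $C_c(\R)$ with $1-T_*1+z\ge2c$. Then $(1-T_*)\big(1+(1-T_*)^{-1}z\big)\ge2c$. We obtain $w_*$ by cutting off $(1-T_*)^{-1}z$ far away.
\end{proof}

\section{Approximate solutions}\label{S4}

\textbf{A formal solution with a corner.}
Let $\mathfrak m$ be smooth, concave, and non-decreasing, with $\mathfrak m(z)=2z$ for $z\le\frac14$ and $\mathfrak m(z)=1$ for $z\ge1$. The film at time $0$ will be the graph of
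\[
h(x)=x^{n_0}\prod_{n>n_0}\mathfrak m(x/\delta_n),
\]
where $n_0$ is large and $\delta_n\downarrow0$ very fast.

Take a smooth embedded clockwise curve $X^0:\R\to\HH$ with the following ends. For large $-\sigma$ (the arm), $X^0=y\mathbf e$ with $y=e^\sigma$. For large $\sigma$ (the film), $X^0=(x,h(x))$ with $x=e^{-\sigma}$. Let $\nu^0$ be a smooth transversal field equal to $(1,0)$ on the arm and to $(0,h(x))$ on the film. For $X=X^0+w\nu^0$ and $U=\partial_2\psi_D(0)$, equation \eqref{eq} becomes
\begin{equation}\label{F}
w_t=F(w):=-\frac{[\nabla\psi_D(X)-\nabla\psi_D(0)]\cdot\partial X}{\nu^0\wedge\partial X}.
\end{equation}
Substitute $w=\sum w_jt^j$ and expand under the integral sign in \eqref{grad}. Let $F_j(w_0,\dots,w_j)$ be the coefficient of $t^j$.

Put $\omega(x)=x^{-\beta}|\log x|$. Let $\cX_j^k$ be the space of $C^k$ functions whose $\sigma$-derivatives up to order $k$ are $O(y^\mu)$ on the arm and $O(\omega^j)$ on the film. Let $J_n=\lceil\frac{3n}{2\beta}\rceil$. We postpone the proof of the next lemma to Appendix \ref{SA}.

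\begin{lemma}\label{formal}
There are $\mu\in(1,1+\beta)$, $n_0$, numbers $\delta_n$ and $M_n$, and functions $w_j\in\bigcap_k\cX^k_j$ such that $(j+1)w_{j+1}=F_j(w_0,\dots,w_j)$ for all $j\ge0$. The function $w_0$ is small in $\cX^2_0$ and supported on the arm, and $\|w_j\|_{\cX^n_j}\le M_n$ for $j\le J_{n+1}$. Each $\delta_n$ is chosen after $M_n$ and can be taken arbitrarily small.
\end{lemma}

We take $\delta_n\le\delta_{n-1}^n$. We also take $\delta_n$ so small that $|\log\delta_n|$ exceeds $n^2$, $M_n$, $\prod_{i<n}(2/\delta_i)$, and the constant $K_n$ in the proof of Lemma \ref{taylor}. Let $n(x)=n$ for $x\in(\delta_{n+1},\delta_n]$. Then for any fixed $C,\lambda>0$,
\begin{equation}\label{hsize}
n(x)-1\le \frac{x\,\partial_xh}h\le n(x),\qquad h(x)=x^{n(x)+O(1)},\qquad n(Cx^\lambda)=n(x)+O(1).
\end{equation}

The function $\Phi_0(t)=h(t^{1/\beta})$ vanishes to infinite order at $0$. The flux $\Phi$ defined below satisfies $\Phi=\Phi_0^{1+o(1)}$, so the following notation means the same for both:
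\begin{itemize}
\item $O(\Phi^{\lambda-})$ means $O(\Phi^{\lambda'})$ for every $\lambda'<\lambda$;
\item $O(\Phi^{\lambda+})$ means $O(\Phi^{\lambda'})$ for some $\lambda'>\lambda$.
\end{itemize}
In particular, all powers of $t$ are $O(\Phi^{0-})$. Time is always assumed to be small.

We often interpolate on boxes of size $1\times t^2$ in $(\sigma,t)$. Suppose a function is $O(\Phi^\lambda)$ and all its derivatives are $O(\Phi^{-C})$ for one fixed $C$. Then all its derivatives are $O(\Phi^{\lambda-})$.

Let $t_n=\delta_n^\beta$ and define
\[
W=\sum_jw_jt^j\chi_j(t),\qquad\chi_j(t)=\chi(t/t_n)\ \text{ for }J_{n-1}<j\le J_n,
\]
with $\chi_j=1$ for $j\le J_{n_0}$. Fix $q\in(\frac1p,1)$ and let $\rho=t^{q/\beta}$. Since $M_n\le|\log\delta_n|$, all derivatives of $W$ are $O(y^\mu)$ on the arm and are bounded on compact sets of $\sigma$. On the part $x\ge\rho/8$ of the film we have $t\omega\le t^{(1-q)/2}$. There $W=o(1)$ and $\partial_t^i\partial^jW=O(\omega^i)$, and we write $H^W=h(1+W)$.

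For $\lambda\ge\rho/8$, let $D^\lambda(t)$ be the patch bounded by $X^0+W\nu^0$, with the film replaced by the graph of $(1-\chi(x/\lambda))H^W$. Its boundary lies on the axis for $x\le\lambda$. Put $\Psi^\lambda=\psi_{D^\lambda}-\partial_2\psi_{D^\lambda}(0)x_2$. We use the superscript $\circ$ when $\lambda=\rho/8$, and from now on $U(t)=\partial_2\psi_{D^\circ}(0)$.

\begin{lemma}\label{taylor}
Outside the part $x<\rho$ of the film, the residual \eqref{eq} of $\partial D^\circ$ is $O(r\Phi^{1+})$.
\end{lemma}

\begin{proof}
Let $t\in(t_{n+1},t_n]$ and $J=J_n$, so that $t^J=\Phi_0^{3/2+o(1)}$. Freeze $\lambda=\rho(t)/8$ and the numbers $\chi_j(t)$. We expand the residual of $\sum w_j\tau^j\chi_j(t)$ in $\tau\in[0,t]$. Below, $K_n$ depends only on $n$ and $M_n$, and $C$ is independent of $n$.

By Lemma \ref{formal}, the Taylor coefficients of order $j<J$ come only from the part of the film that was cut off. Away from the diagonal, $G^+(X,X')$ and $G(X,X')/(X_2X_2')$ are smooth functions of the squares of the heights. So the $j$th coefficient is at most
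\[
K_nr\lambda^{-C}\sup_{x\le2\lambda}x^{-3}h^2\omega^j .
\]
By \eqref{hsize} the supremum is attained at $2\lambda$. Since $t\omega(2\lambda)\le1$, these terms contribute $O(r\Phi^{2q-})$.

By Lemma \ref{kernel}, the $J$th derivative in $\tau$ is at most $K_nr\lambda^{-C}\sup_{x\ge\lambda}h\omega^J$. This supremum is attained at $\lambda$. So the Taylor remainder is bounded by
\[
K_nr\lambda^{-C}h(\lambda)(t\omega(\lambda))^J=r\Phi_0^{\,q+\frac32(1-q)+o(1)} .
\]
The terms containing $\partial_t\chi_j$ have $j>J$ and obey the same bound. Both $2q$ and $q+\frac32(1-q)$ exceed $1$.
\end{proof}

\textbf{The film near the corner.}
For small $x$, let $v(x,t)=\partial_2\Psi^\lambda(x,0)$ with $\lambda=4(x+\rho\chi(x/\rho))$. By \eqref{grad}, the function $v/(c_0x^s)-1$ is $O(x^{\mu-1})$, and so are all its derivatives with respect to $t$ and $\log x$. Let $H$ solve
\[
H_t=\partial_x(vH),\qquad H(x,0)=h(x).
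\]
In the variable $\zeta=x^\beta/(\beta c_0)$, the characteristics have speed $-1+o(1)$ and reach $x=0$ in finite time. The one through $(\zeta,t)$ starts at $\zeta_0=(\zeta+t)(1+o(1))$, and $\partial_t\zeta_0=1+o(1)$. Along it, $\log(vH)$ changes at the rate $v_t/v=o(1)$. We can therefore define
\[
\Phi(t)=\lim_{x\to0}(vH)(x,t),\qquad\ell=\Phi^{1/p},\qquad b=\dot\ell/\ell .
\]
By \eqref{hsize}, $\Phi=\Phi_0^{1+o(1)}$, $tb\to\infty$, and $tb\lesssim|\log t|$. All derivatives of $\log H$ in $t$ and $\log x$ are bounded by powers of $1/t$. Moreover,
\begin{equation}\label{flux}
vH\gtrsim\Phi,\qquad vH=O(\Phi^{1-})\ \text{ for }x^\beta\le t,\qquad vH=O(\Phi^{q-})\ \text{ for }x\lesssim\rho .
\end{equation}

We claim that
\begin{equation}\label{match}
H^W-H=O(\Phi^{1+})\qquad\text{on }[\rho,2\rho].
\end{equation}
Let $x\in[\rho(t),3\rho(t)]$ and consider any time $\tau\le t$. The patches that define $\Psi^\circ$ and $v$ differ within a strip of height $O(\Phi(t)^{q-})$. Their frame velocities differ by $O(\Phi(t)^{2q-})$. By \eqref{Gsize}, $\psi\in C^{1,s}$, and $qp>1$,
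\begin{equation}\label{lin}
\Psi^\circ(x,z)=v(x)z+O(\Phi^{1+})\qquad\text{whenever }z=O(\ell\Phi^{0+}),
\end{equation}
with $\Phi$ and $\ell$ evaluated at $t$. At $\tau=t$ the same argument proves \eqref{lin} for all $x\le3\rho$.

Lemma \ref{taylor}, \eqref{lin}, and interpolation give $H^W_\tau-\partial_x(vH^W)=O(\Phi(t)^{1+})$. Characteristics move only by $o(\rho)$ during $[0,t]$, and $\int|v_x|\,d\tau=o(1)$ along them. This proves \eqref{match}.

\smallskip
\textbf{Gluing.}
Let $r_1=\ell^{1-c}$, with $c\in(0,\frac14)$ so small that $r_1^{\mu+s}=O(\Phi^{1+})$. Define the closed curve $X(\cdot,t)$ to be $\ell X_*$ near the origin and $X^0+W\nu^0$ away from it. On the arm, with $y=X_2$, we join these by
\[
X_1=y\cot\gamma+\chi(y/r_1)\,\ell\xi_*(y/\ell)+(1-\chi(y/r_1))W .
\]
On the film, with $x=X_1$, we join them by
\[
X_2=\chi(x/r_1)\,\ell h_*(x/\ell)+(1-\chi(x/r_1))\big[\chi(x/\rho)H+(1-\chi(x/\rho))H^W\big].
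\]

From now on $\sigma$ is the parameter of $X_*$. Thus $y=\ell e^\sigma$ on the arm and $x=\ell e^{-\sigma}$ on the film. It ranges over $[-\Lambda,\Lambda]$ with the endpoints identified, where $\Lambda=|\log\ell|$, and the parameter of $X^0$ is $\sigma-\Lambda\sgn\sigma$. The curves are uniformly admissible, with $r\approx\ell e^{|\sigma|}$. By construction and \eqref{flux},
\begin{equation}\label{geom}
\partial^jX=O(r),\quad \partial_t^i\partial^jX=O(r\Phi^{0-}),\quad\partial_t^i\partial^jX_2=O(X_2\Phi^{0-}),\quad r^sX_2\gtrsim\Phi .
\end{equation}
On the part $r_1\lesssim x\lesssim\rho$ of the film we have $X_2=O(\ell\Phi^{0+})$.

\begin{proposition}\label{approx}
Let $\Psi$ be the stream function of $X$ as in \eqref{eq}.

(a) $\nabla\Psi(0)-\ell^s\nabla\psi_*(0)$ and all its time derivatives are $O(\ell^s\Phi^{0+})$.

(b) $\Res(X)=\partial e-f$, where $e$, $f$, and all their derivatives are $O(\Phi^{1-})$, and $f$ is supported where $X_2\gtrsim1$. For some $c>0$, the function $e$ and its derivatives are $O(\Phi^{1+})$ on the film and on $\{r\le\ell\Phi^{-c}\}$.
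\end{proposition}

\begin{proof}
The patch differs from $D^\circ$ by three sets:
\begin{itemize}
\item the part of $S\setminus\ell D_*$ at distance $O(r_1)$ from the origin, which has area $O(\Phi r_1^\beta)$;
\item a layer of width $O(y^\mu)$ along the part $y\le2r_1$ of the arm;
\item the region under the film for $r_1\le x\le2\rho$.
\end{itemize}
The second contributes $O(r_1^{\mu+s})$ to $\Psi$. The third contributes $O(\Phi^{1+})$, by \eqref{Gsize}. Also $\Psi^\circ=\psi_0+O(|x|^{\mu+s})$, by \eqref{grad}. Hence \eqref{Ntail} gives $\Psi-\Psi^\circ=O(\Phi)$ everywhere, and
\begin{equation}\label{near}
\Psi(x)=\Phi\,\psi_*(x/\ell)+O(\Phi^{1+})+O(\Phi x_2/r_1)\qquad\text{for }|x|\lesssim r_1 .
\end{equation}

At a film point with $r\ge r_1$, the first set contributes $O(\Phi^{1+})$ too. Indeed, its part outside a strip of height $O(\ell\Phi^{0+})$ is at distance $\gtrsim r$, and so contributes $O(\Phi\vt(r_1/r)^{1+\beta})$. Thus
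\begin{equation}\label{onfilm}
\Psi-\Psi^\circ=O(\Phi^{1+})
\end{equation}
on that part of the film, and at points of comparable height.

To prove (a), we integrate $\partial_{x_2}G(0,y)=2\beta y_2|y|^{-2-\beta}$ over the same sets and use $\nabla\Psi^\circ(0)=0$. The first set gives $\ell^s\partial_2\psi_*(0)+O(\Phi/r_1)$. The second gives $O(r_1^{\mu-\beta})$, and the third gives $O(\ell^2r_1^{-1-\beta})$. All three errors are $O(\ell^s\Phi^{0+})$. The time derivatives are handled by Lemma \ref{kernel}, \eqref{geom}, and interpolation.

For (b) we estimate $E(\sigma)=\int_0^\sigma\Res(X)$ in three regions.

Where $r\lesssim r_1$, the term $X_t\wedge\partial X$ contributes $O(r_1^2\Phi^{0-})=O(\Phi^{1+})$. By \eqref{near}, $\Psi\circ X=O(\Phi)$ there. The same formula gives $\Psi\circ X=\Phi+O(\Phi^{1+})$ for $r\le\sqrt{\ell r_1}$ and on the film up to $x=r_1$.

On the part $r_1\le x\le2\rho$ of the film, $\Psi\circ X=vX_2+O(\Phi^{1+})$ by \eqref{lin} and \eqref{onfilm}. For $x\in[r_1,2r_1]$, both $vH$ and $v\ell h_*(x/\ell)$ equal $\Phi+O(\Phi^{1+})$. The first does so by the definition of $\Phi$, and the second by \eqref{lin}, \eqref{near}, and \eqref{onfilm}. For $x\in[2r_1,2\rho]$, the equation for $H$ and \eqref{match} give $\Res(X)=\partial(\Psi\circ X-vH)+O(r\Phi^{1+})$.

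On the rest of the curve, $\Res(X)=\partial\big((\Psi-\Psi^\circ)\circ X\big)+O(r\Phi^{1+})$ by Lemma \ref{taylor}.

It follows that $E=O(\Phi)$ everywhere, and $E=O(\Phi^{1+})$ on the sets named in (b). Let $f$ be $-\oint\Res(X)$ times a unit bump function supported where $X_2\gtrsim1$, and let $e=\int_0^\sigma(\Res(X)+f)$. The derivative bounds follow by interpolation.
\end{proof}

\section{Uniform-in-$\eps$ estimates for the correction}\label{S5}

Let $\Xi=\chi(3|\sigma|/\Lambda)^2$. We apply Lemma \ref{normal} with
\[
\cS=\partial_t-\big[(1-\Xi)\,b\sgn\sigma+M\big]\partial .
\]
Here $M\ge0$ is a smooth compactly supported function of the parameter of $X^0$, chosen in Lemma \ref{operator}. Where $\Xi=1$, the field $\cS$ follows the dilation of $\ell X_*$. Where $\Xi=M=0$, it is the time derivative at fixed $y$ on the arm and at fixed $x$ on the film.

Below, $Z$ stands for $\cS$ or $\partial$, and $\cS$ acts on densities such as $\eta$ by $L$. For $r\gtrsim r_1$ and $r\le\ell^{1/4}$, the curve is within relative distance $O(\Phi^{0+})$ of $\partial S$. The definition of $X$ therefore gives
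\begin{equation}\label{dil}
\begin{gathered}
Z^I(\cS X-b\Xi X)=O(r\Phi^{0+})\ \text{ for }r\le\ell^{1/4},\qquad Z^IX=O(r)\ \text{ where }\Xi=0,\\
|\cS\log X_2-b\Xi|\lesssim\vt^{-s/8}.
\end{gathered}
\end{equation}
For the last bound, note that its left side is unbounded only on the part $x\ge r_1$ of the film. There it is $O(\Phi^{0-})$ for $x\le2\rho$, where $\vt=O(\Phi^{0+})$. It is $O(\omega)$ for $x\ge2\rho$, where $\vt\approx h/x$.

For $\eps>0$ put $\chi_\eps=1-\chi(t/\eps)$. We consider the problem
\begin{equation}\label{sys}
L\eta+\partial\varphi=\chi_\eps f,\qquad\varphi=\cN(\eta)+\chi_\eps e,\qquad\eta=0\ \text{ for }t\le\eps .
\end{equation}
By Lemma \ref{normal}, $X^\eta$ solves \eqref{eq} for $t\ge2\eps$. All constants below are independent of $\eps$.

We write $\|\cdot\|_2$ for the norm of $L^2(r^\beta d\sigma)$, and note that this measure has mass comparable to $1$. We also write $\hat\eta=r^{-\beta}\eta$, $\eta_m=L^m\eta$, and $\varphi_m=\cS^m\varphi$. With a small $\kappa>0$, let
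\[
\mathbf m=\min\{r^sX_2,\ \Phi\,(r/\ell)^\kappa\}\gtrsim\Phi .
\]
For $k\ge10$ and a constant $c_1>0$ to be fixed later, our bootstrap hypothesis is
\begin{equation}\tag{$B_k$}
|Z^I\eta|\le C_k\Phi^{c_1}r^\beta\mathbf m\qquad\text{for }|I|\le k .
\end{equation}
It is always understood to include $(B_{10})$ with $C_{10}=1$.

\begin{lemma}\label{operator}
There are $M$ and $\kappa$ such that $(B_k)$ implies the following for small $t$, with $\cA=\cA[\eta]$.

(a) We have $a\approx r^{-\beta}$ and $\oint\xi\,\cA\xi\,d\sigma\approx\|\hat\xi\|_2^2$. The norms of $\cA\xi$ and $\hat\xi$ are comparable in $L^2(r^\beta d\sigma)$, in $L^\infty$, and in $r^\kappa L^\infty$. The same holds for $\tilde\cA=\int_0^1\cA[\tau\eta]\,d\tau$.

(b) Let $\dot\cA=\cS\cA-\cA L$. Then $\oint\xi\,\dot\cA\xi\,d\sigma\le o(b)\|\hat\xi\|_2^2$ as $t\to0$. Where $\Xi=0$,
\[
|\dot\cA\xi|\le o(b)|\hat\xi|+\vt^{s/8}O(\Phi^{0-})\|\hat\xi\|_\infty .
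\]

(c) For $1\le|I|\le2k-2$ and $0\le m\le2k-3$, in both $\|\cdot\|_2$ and $\|\cdot\|_\infty$,
\begin{gather}
\|Z^I\cN(\eta)-\cA Z^I\eta\|\le O(\Phi^{0-})\sum_{|J|<|I|}\|\widehat{Z^J\eta}\|,\label{comm1}\\
\|\cS^{m+1}\cN(\eta)-\cA\eta_{m+1}-(m+1)\dot\cA\eta_m\|\le O(\Phi^{0+})\|\hat\eta_m\|+O(\Phi^{0-})\sum_{j<m}\|\hat\eta_j\|.\label{comm2}
\end{gather}
\end{lemma}

\begin{proof}
We begin with an observation. A variation $\xi$ of $\eta$ with $|\xi|+|\partial\xi|\le r^\beta\mathbf m$ makes the quantities \eqref{rel} bounded. It changes $\nabla\Psi^\eta(0)$ by
\[
O\Big(\oint|\xi|\,r^{-1-\beta}d\sigma\Big)=O(\Phi/\ell)=O(\ell^s).
\]
By Lemma \ref{kernel}, derivatives of $a$ in any number of such directions are therefore $O(r^{-\beta})$, and those of the kernel of $K$ are $O(G)$. Derivatives $Z$ that fall on the coordinates $Y$ cost a further factor $O(\Phi^{0-})$, by \eqref{geom} and Proposition \ref{approx}(a).

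(a) By the observation it suffices to prove, for $\eta=0$, that $a\approx r^{-\beta}$ and that $T\varphi=K(\varphi/a)$ satisfies
\begin{equation}\label{super}
Tw_*\le w_*-c .
\end{equation}
Indeed, \eqref{super} inverts $1-T$ on $L^\infty$. By Schur's test it also gives $|\oint\xi K\xi|\le(1-c')\oint a\xi^2$. Conjugation by $r^\kappa$ changes $T$ by $O(\kappa)$, by Lemma \ref{kernel}(a).

For $\eta=0$ we have
\[
a=\frac{\nabla\Psi\cdot\nu}{|\partial X|^2}+M+O(1+b\Xi).
\]
By \eqref{grad} and Proposition \ref{approx}(a), $\ell^\beta a\to a_*$ locally uniformly in $\sigma$ as $t\to0$. For $\ell\ll r\ll1$ the same formulas give $\nabla\Psi=\nabla\psi_0+o(r^s)$. So $a\gtrsim r^{-\beta}$ for small $r$, for any $M\ge0$. We will take $M$ large on the rest of the curve.

Using \eqref{conegap}, choose $\sigma_1$ large and $\delta$ small so that \eqref{super} holds for $|\sigma|\ge\sigma_1$ and $r\le\delta$. Increasing $M$ preserves this. For $|\sigma|\le\sigma_1$ and small $t$, \eqref{super} follows from Proposition \ref{profile}(c). Finally, for $r\ge\delta$, the contribution of $r'\le\delta'$ to $Tw_*$ is small if $\delta'\ll\delta$. The remaining contribution is small if $M$ is large on $\{r\ge\delta'\}$.

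(b) The operator $\dot\cA$ is multiplication by $\cS a-(\partial B)a$, minus the operator with kernel $(\cS+\cS')G$. Here $\partial B=O(1+b/\Lambda)=o(b)$.

By $(B_k)$, the curve $X^\eta$ satisfies \eqref{dil} up to the orders we need. Fix $\sigma$, and split the variation $\cS X^\eta$ into the dilation $b\,\Xi(\sigma)X^\eta$ and a remainder. The dilation acts on the kernels by homogeneity. For the remainder, the first quantity in \eqref{rel} is $o(b)(1+|\log(r/r')|)$. The second has an additional term $O(\vt^{-s/8})$ or $O(\vt'^{-s/8})$. Lemma \ref{kernel} gives
\[
(\cS+\cS')G=-\beta b\sqrt{\Xi\Xi'}\,G+o(b)(\vt\vt')^{s/8}\big(1+|\log(r/r')|\big)\Gamma .
\]
It also gives, together with Proposition \ref{approx}(a),
\[
\cS\big(\nabla\Psi^\eta(X^\eta)\big)=sb\,\Xi\,\nabla\Psi^\eta(X^\eta)+o(b)r^s .
\]
Here we used that $\nabla\Psi^\eta(0)=O(\ell^s)$ is $o(r^s)$ wherever $\Xi\ne1$.

Next, $\cS Y_\eta=-b\Xi Y_\eta+o(b)/r$. The $\cS$-derivative of $\cS Y\wedge Y_\eta$ is $O(\Phi^{0-})$ for $r\le\ell^{1/4}$ and $O(1)$ elsewhere. Hence $\cS a=-\beta b\Xi a+o(b)r^{-\beta}$. Altogether, as quadratic forms,
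\begin{equation}\label{red}
\dot\cA=-\beta b\,\sqrt\Xi\,\cA\sqrt\Xi+o(b)r^{-\beta}.
\end{equation}
The first term is non-positive by (a) and $b>0$. The pointwise bound follows from the same formulas.

(c) The definition of $\cN$ commutes with reparametrizations. So $Z^I\cN(\eta)$ is a sum of terms
\[
(Z^{I_0}D^l\cN)(Z^{I_1}\eta,\dots,Z^{I_l}\eta),
\]
in which $Z^{I_0}$ falls on the coordinates. If $l=0$, we write $\cN(\eta)=\tilde\cA\eta$. If $l\ge1$, we use the symmetry of $D^l\cN$ to write the term as a derivative of $\cA$ applied to the factor of highest order. The other factors have order at most $k-1$, so the observation and $(B_k)$ apply to them. This gives \eqref{comm1}.

In $\cS^{m+1}\cN(\eta)$, the terms containing $\eta_m$ add up to $(m+1)\dot\cA\eta_m$ when $m\ge2$. When $m\le1$ they do so up to terms with a second factor $\eta$ or $\eta_1$, and such terms gain $O(\Phi^{0+})$. This gives \eqref{comm2}.
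\end{proof}

\begin{lemma}\label{energy}
$(B_k)$ implies $\|\widehat{Z^I\eta}\|_\infty+\|Z^I\varphi\|_\infty=O(\Phi^{1-})$ for $|I|\le2k-4$.
\end{lemma}

\begin{proof}
We first show by induction on $m\le2k-3$ that $\|\varphi_m\|_2+\|\hat\eta_m\|_2=O(\Phi^{1-})$. Applying $L^m$ to \eqref{sys} gives
\begin{equation}\label{sysm}
\eta_{m+1}+\partial\varphi_m=L^m(\chi_\eps f).
\end{equation}
Let $\xi=\cA^{-1}\varphi_m$ and $\mathcal E=\oint\xi\varphi_m\,d\sigma\approx\|\varphi_m\|_2^2$. By \eqref{comm1} and the induction hypothesis, or by $\cN(\eta)=\tilde\cA\eta$ if $m=0$,
\[
\|\hat\eta_m-\hat\xi\|_2\le O(\Phi^{0+})\mathcal E^{1/2}+O(\Phi^{1-}).
\]
Since $\cA L\xi=\varphi_{m+1}-\dot\cA\xi$, we have
\[
\frac{d\mathcal E}{dt}=2\oint\xi\varphi_{m+1}-\oint\xi\,\dot\cA\xi .
\]
We insert \eqref{comm2}. By the symmetry of $\cA$ and \eqref{sysm}, the term of highest order is
\[
\oint\xi\,\cA\eta_{m+1}=\oint\varphi_m\big(L^m(\chi_\eps f)-\partial\varphi_m\big)=O(\Phi^{1-})\mathcal E^{1/2}.
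\]
Lemma \ref{operator}(b) now yields
\[
\frac{d\mathcal E}{dt}\le(2m+1)\oint\xi\,\dot\cA\xi+O(\Phi^{0+})\mathcal E+O(\Phi^{1-})\mathcal E^{1/2}\le o(b)\mathcal E+O(\Phi^{1-})\mathcal E^{1/2}.
\]
As $pb=\dot\Phi/\Phi$ and $\mathcal E=0$ for $t\le\eps$, Gr\"onwall's inequality gives $\mathcal E^{1/2}=O(\Phi^{1-})$.

For $m\le2k-4$, \eqref{sysm} gives $\oint|\partial\varphi_m|\,d\sigma=O(\Phi^{1-})$, and so $\|\varphi_m\|_\infty=O(\Phi^{1-})$.

We finish by induction on $|I|$ and, for fixed $|I|$, on the number of factors $\partial$. If $Z^I$ contains $\partial$, then \eqref{sys} expresses $Z^I\varphi$ through $f$ and derivatives of $\eta$ that have already been estimated. In all cases, the bound on $Z^I\varphi$ gives the bound on $Z^I\eta$ by Lemma \ref{operator}(a,c).
\end{proof}

The bound $O(\Phi^{1-})$ is not enough near the corner and on the film, where $\mathbf m\approx\Phi$. But these regions receive their flux from the film, where the error is smaller.

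\begin{lemma}\label{gain}
There is $c_2>0$, independent of $c_1$, such that $(B_{10})$ implies $|\hat\eta|\lesssim\Phi^{c_2}\mathbf m$.
\end{lemma}

\begin{proof}
None of the gains $O(\Phi^{\lambda+})$ in this proof depends on $c_1$.

Fix $t$. Consider the part $\ell(t)^{1/4}\le x\le2\rho(t)$ of the film at times $\tau\le t$. There $\Xi=M=f=0$, and $\vt=O(\Phi(t)^{q-1/4-})$ by \eqref{flux}. We apply $\cS$ to $\varphi=\cN(\eta)+\chi_\eps e$ and use $\eta_1=-\partial\varphi$. The term in which $\cS$ falls on the coordinates obeys the pointwise bound in Lemma \ref{operator}(b), by the same proof. Lemmas \ref{kernel}(a) and \ref{energy} then give
\[
|\cS\varphi+a\,\partial\varphi|\le o(b)|\hat\eta|+\vt^{s/8}O(\Phi^{1-})+O(\Phi^{1+}).
\]
From $\tilde\cA\eta=\varphi-\chi_\eps e$ we also have, everywhere,
\begin{equation}\label{local}
|\hat\eta|\lesssim|\varphi|+|e|+\vt^{s/4}O(\Phi^{1-}).
\end{equation}

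Since $a\approx x^{-\beta}$, the quantity $x^\beta$ increases by $O(t)\ll\rho^\beta$ along a backward characteristic of $\cS+a\partial$. So a backward characteristic that starts in $[\ell^{1/4},\rho]$ at time $t$ stays in the above region. Integrating along it gives $\varphi=O(\Phi^{1+})$ on this interval.

This bound extends to all points with $r\le\ell^{1/4}$, because $\partial\varphi=-\eta_1=O(r^\beta\Phi^{1-})$ there. By Proposition \ref{approx}(b), $\tilde\cA\eta=O(\Phi^{1+})$ for $r\le\ell\Phi^{-c}$. Since $\tilde\cA\eta=O(\Phi^{1-})$ everywhere, we get $\tilde\cA\eta=O(\Phi^{1+})(r/\ell)^\kappa$. Lemma \ref{operator}(a) then gives
\begin{equation}\label{wt}
\hat\eta=O(\Phi^{1+})(r/\ell)^\kappa .
\end{equation}

It remains to show that $\hat\eta=O(\Phi^{0+})r^sX_2$. For $r\le\ell\Phi^{-c'}$ with $c'$ small, this follows from \eqref{wt} and \eqref{geom}. On the part $\ell\Phi^{-c'}\le r\le\rho$ of the film we have $\vt=O(\Phi^{0+})$, and it follows from \eqref{local}. At all other points $r^sX_2\ge\Phi^{1-c''}$ for some $c''>0$, and it follows from Lemma \ref{energy}.
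\end{proof}

\section{Proof of Theorem \ref{main}}\label{S6}

For fixed $\eps$, problem \eqref{sys} is locally solvable in smooth functions. Indeed, the expansion in Lemma \ref{operator}(c) gives
\[
\partial^{m+1}\cN(\eta)=\partial(\cA\,\partial^m\eta)+O_{L^2}(\|\eta\|_{H^m}).
\]
Also $\oint\xi\,\partial(\cA\xi)=\frac12\oint\xi\,[\partial,\cA]\xi=O(\|\xi\|_{L^2}^2)$. The constants depend on $\eps$ and on the $C^{m/2+3}$ norm of $\eta$. The usual argument with Friedrichs mollifiers gives a smooth solution. The same estimates show that it continues while $(B_{10})$ holds.

Let $c_1=c_2/5$ and assume $(B_k)$. On a box of size $1\times t^2$, the weight $\mathbf m$ changes by at most a power of $t$. We interpolate between Lemmas \ref{gain} and \ref{energy}, using $\mathbf m\gtrsim\Phi$ and $\frac{k+1}{2k-4}\le\frac{11}{16}$. This gives
\[
|Z^I\eta|\lesssim\Phi^{c_2/4}r^\beta\mathbf m\qquad\text{for }|I|\le k+1 .
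\]
For $k=10$ this strictly improves $(B_{10})$ on an interval $(0,t_0]$ that is independent of $\eps$. So the solution exists there. By induction it satisfies every $(B_k)$, uniformly in $\eps$.

By the Arzel\`a--Ascoli theorem, a subsequence converges as $\eps\to0$, smoothly on compact subintervals of $(0,t_0]$. The limit $X^\eta$ solves \eqref{eq} and satisfies all $(B_k)$. In particular, it is a smooth embedded closed curve with $X^\eta_2\approx X_2>0$.

As $t\to0$, this curve converges to $X^0+w_0\nu^0$, smoothly away from the origin. The limit has a corner of angle $\gamma$ because $\mu>1$. Moreover, $\ell^{-1}X^\eta\to X_*$ locally smoothly. Since $X_*$ is not a straight line, the squared curvature of $X^\eta$ has integral at least $c/\ell$. Its distance to the axis is $O(\ell)$, and $\ell$ vanishes to infinite order at $t=0$.

Finally, we translate by $(-\int_0^tU,0)$ to return to the fixed frame, and we undo the reversal and rescaling of time. This gives the required solution.\qed

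\appendix

\section{Proof of Lemma \ref{formal}}\label{SA}

Let $h_n$ be the product defining $h$, truncated after the index $n$. It is a multiple of $x^n$ near $0$. We work with the film $h_n$ and with an order $J$ such that $\beta(J+1)\le2n-4$. Define $\cY_j^k$ like $\cX_j^k$, with the weights $y^{\mu-\beta}$ on the arm and $\omega^{j+1}$ on the film. For $k\ge J+3$ consider
\[
\cG:\prod_{j=0}^{J+1}\cX_j^{k-j}\to\prod_{j=0}^J\cY_j^{k-j-1},\qquad\cG(w)_j=(j+1)w_{j+1}-F_j(w_0,\dots,w_j).
\]

\smallskip
\textbf{Mapping properties.}
We claim that for $\mu\in(1,1+\beta)$, the map $\cG$ is smooth on the set where $w_0$ is small. We differentiate \eqref{grad} as in Lemma \ref{kernel}. This costs one derivative of the $w_i$.

A factor $w_i$ evaluated on the arm has relative size $O(r^{\mu-1})$. Because $\mu-1<\beta$, it is integrable against the kernel bound, and it contributes $O(r^{\mu-\beta})$ to \eqref{grad}. The exact sector contributes nothing to $F$ on the arm, by Lemma \ref{corner}. The distant part of the curve contributes $O(r)$.

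A factor $w_i$ evaluated on the film has relative size $O(\omega^i)$. Away from the diagonal the kernels are smooth in the squares of the heights, as in Lemma \ref{taylor}. So factors at a distant film point $x'$ come with $h_n(x')^2$, and $h_n^2\omega^j\lesssim x'^3$. Hence $F_j=O(y^{\mu-\beta})$ on the arm.

At a film point, the two components of \eqref{grad} are $O(h_nx^{-\beta})$ and $O(x^s)$. Therefore
\begin{equation}\label{filmF}
F_j=O(x^{-\beta}\omega^j)=O(\omega^{j+1}/|\log x|)\qquad\text{on the film}.
\end{equation}
The same bounds hold for derivatives with respect to $w$, and the claim follows.

These estimates also show that replacing $h_n$ by $h_n\mathfrak m(x/\delta)$ changes $\cG$ by $o(1)$ in $C^1_{\rm loc}$ as $\delta\to0$. For the values on $x\lesssim\delta$ we use \eqref{filmF}, and for all other values we use the factor $x'^3$.

\smallskip
\textbf{The linearization at the sector.}
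On the arm of the exact sector, the derivative of $F$ is $\mathcal L_0=-\partial_y\cA_0^{\rm ren}$, where
\[
\cA_0^{\rm ren}\xi=a_0y^s\xi-\int_0^\infty\big[G(y\mathbf e,y'\mathbf e)-y\,\partial_{x_2}G(0,y'\mathbf e)\big]\xi(y')\,dy' .
\]
For $\beta<\mu<1+\beta$, the operator $y^{-\mu-s}\cA_0^{\rm ren}y^\mu$ is $a_0$ minus a convolution in $\log y$ with an $L^1$ kernel. Its symbol is the restriction to $\operatorname{Re}z=\mu$ of a function that is holomorphic in this strip. That function tends to $a_0$ as $|\operatorname{Im}z|\to\infty$, uniformly on closed substrips.

Hence there is an interval $[\mu_-,\mu_+]\subset(1,1+\beta)$ over which the symbol has no zeros. By Wiener's lemma and integration from $y=0$, the operator $\mathcal L_0$ has a right inverse
\[
\mathcal L_0^{-1}:y^{\mu-\beta}C^{k-1}\to y^\mu C^k,
\]
with derivatives taken in $\log y$. It is the same operator for all $\mu\in[\mu_-,\mu_+]$.

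Fix $\mu\in(\mu_-,\mu_+]$. For $z$ in the $j$th target space let
\[
P_\delta z=\chi(y/\sqrt\delta)\,\mathcal L_0^{-1}\big(\chi(y/\delta)z\big),
\]
where the cutoffs are extended by zero off the arm. Using the weight $\mu_-$, we see that the outer cutoff changes this function by $O(\delta^{(\mu-\mu_-)/2})\|z\|$ in $y^\mu C^{k-j}$.

Let $\xi$ be supported in $y\le2\sqrt\delta$. By the kernel bounds above, the following are all $o(1)\|\xi\|$ in their target spaces as $\delta\to0$:
\begin{itemize}
\item $(\partial_{w_j}F_j)\xi-\chi(y/\delta^{1/4})\mathcal L_0\xi$;
\item $(\partial_{w_j}F_i)\xi$ for $i>j$;
\item $\xi$ itself, as an element of $\cY_{j-1}$.
\end{itemize}
Indeed, on $y\lesssim\delta^{1/4}$ the curve and all the $w_i$ differ from the sector by a relative amount $o(1)$. On the rest of the arm and on the distant part, the variation of \eqref{grad} is $O(\delta^{(\mu-\beta)/2})\|\xi\|$. On the film we gain a factor $\min\{x,\sqrt\delta\}^{\mu-1}$.

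So if we place $-P_\delta z$ in the $j$th component, its image under $D\cG(w)$ is $\chi(y/\delta)z$ in the $j$th component, up to an error $o(1)\|z\|$.

\smallskip
\textbf{An approximate right inverse.}
Given $z=(z_0,\dots,z_J)$ and small numbers $d_0,\dots,d_J$, set $\xi_0=0$ and define recursively
\[
\tilde z_j=z_j+\sum_{i\le j}(\partial_{w_i}F_j)\xi_i,\qquad\xi_{j+1}=\frac{1-\chi(y/d_j)}{j+1}\,\tilde z_j .
\]
Then $(D\cG(w)\xi)_j=z_j-\chi(y/d_j)\tilde z_j$. Put $(\mathcal Rz)_j=\xi_j-P_{d_j}\tilde z_j$ for $j\le J$, and $(\mathcal Rz)_{J+1}=\xi_{J+1}$.

We have $\|\tilde z_j\|\le C(d_0,\dots,d_{j-1})\|z\|$. Choosing $d_0,d_1,\dots$ small in this order, we therefore obtain $\|1-D\cG(w)\mathcal R\|\le\frac14$.

Call $w$ \emph{smooth} if it belongs to the above spaces for all $k$. Suppose that $w$ is smooth and that $\cG(w)$ is sufficiently small. The contraction $z\mapsto z-\cG(w+\mathcal Rz)$ then has a small fixed point, and $w+\mathcal Rz$ is a zero of $\cG$. The same $\mathcal R$ works for $C^1$-small perturbations of $\cG$.

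This zero is smooth, by Angenent's parameter trick \cite{Ang}. Conjugate the contraction by the translation $\sigma\mapsto\sigma+\tau$. This only translates $X^0$, $\nu^0$, $w$, and the cutoffs, so the conjugated map is smooth in $\tau$. Hence its fixed point $z(\cdot+\tau)$ is smooth in $\tau$.

\smallskip
\textbf{The induction.}
We can now perform two operations on a smooth finite jet that solves the recursion. Each changes the existing coefficients arbitrarily little in any given $C^k$ norm.

The first operation adds a coefficient. Given $(w_0,\dots,w_J)$, put
\[
w_{J+1}=\frac{1-\chi(y/d)}{J+1}\,F_J .
\]
After an arbitrarily small decrease of $\mu$, we have $\cG(w)\to0$ as $d\to0$. Neither $D\cG$ nor $\mathcal R$ depends on $w_{J+1}$, so we obtain a nearby zero.

The second operation replaces $h_{n-1}$ by $h_n$. If $\delta_n$ is small, this is a $C^1$-small perturbation of $\cG$, so again there is a nearby zero.

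Take $n_0$ so large that $\beta J_{n+1}\le2(n-1)-4$ for all $n>n_0$. Start from $w_0=0$ and $\mu=\mu_+$. At stage $n>n_0$, first extend the jet to order $J_{n+1}$, using the film $h_{n-1}$. Let $M_n$ be one plus the largest of its $\cX^n_j$ norms with $\mu=\mu_-$. Then choose $\delta_n$ and pass to $h_n$.

We keep $\mu>\mu_-$ throughout. We also make the changes so small that each $w_j$ converges in every $\cX_j^k$ with $\mu=\mu_-$, and that the bounds $M_n$ persist. The limits solve the recursion for the film $h$, by dominated convergence. Finally, $(\mathcal Rz)_0$ is supported on the arm, and hence so is $w_0$.\qed

\end{document}
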